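\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\nC}{\mathbf{C}}
\newcommand{\nZ}{\mathbf{Z}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

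\title[Betti numbers of abelian surfaces]{Betti numbers of abelian surfaces\\ via tangent developable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the graded Betti numbers of a general abelian surface of type $(1,d)$ in all degrees less than $2d/5$. This includes a range of degrees in which both rows of the Betti table are nonzero, so that the Hilbert function does not determine them. We also show that the linear strand has length exactly $\lfloor (d-5)/2\rfloor$. For odd $d$, this is one step longer than the construction from rank two bundles suggests. The same results hold for the tangent developable surface of every elliptic normal curve, which confirms two predictions of Park in genus one.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\nC$, and we write $\kappa_{p,q}(X,L)$ for the dimension of the Koszul cohomology group $K_{p,q}(X,L)$. By Voisin's theorem \cite{V1,V2}, a general primitively polarized K3 surface has at most one nonzero Betti number in each degree $p+q$. Its Betti table can therefore be read off from its Hilbert function. Aprodu--Farkas--Papadima--Raicu--Weyman \cite{AFPRW} showed that the tangent developable surface of a rational normal curve has the same Betti table, and Park \cite{Park} gave a geometric proof of this.

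Much less has been known about an abelian surface $A$ with a polarization $L$ of type $(1,d)$. Gross--Popescu \cite{GP} proved that the ideal of a general one is generated by quadrics when $d\ge 10$. Higher syzygies were studied by K\"uronya--Lozovanu \cite{KL}, Ito \cite{Ito} and Rojas \cite{Rojas}, among others. Their results give property $N_p$ for $p$ up to about $\sqrt d$, and do not compute the Betti numbers beyond that point. The Hilbert function only gives
\begin{equation}\label{eq:euler}
\kappa_{n-1,1}-\kappa_{n-2,2}=d\binom{d-3}{n-1}-d\binom{d-3}{n-2}-\binom dn\quad\text{for } 2\le n\le d-1 .
\end{equation}
In contrast with the K3 case, both terms on the left turn out to be nonzero for about $d/6$ values of $n$. To state our formula for them, define integers $c_{a,b}$, depending on $n$, by
$$
\sum_{a,b}c_{a,b}\,x^ay^b=\frac{(1-xy)^{2n}}{(1-x)^n(1-y)^n}.
$$

\begin{theorem}\label{thm:A}
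Let $(A,L)$ be a general polarized abelian surface of type $(1,d)$ with $d\ge 8$.
\begin{enumerate}
\item If $d/3\le n<2d/5$ and $s:=3n-d$, then
$$
\kappa_{n-2,2}(A,L)=\frac dn\sum_{b=0}^{\lfloor s/2\rfloor}(n-1-b)\,(c_{s-b,b}-c_{s-b+1,b-1}).
$$
\item $K_{p,1}(A,L)\ne0$ if and only if $1\le p\le\lfloor (d-5)/2\rfloor$. If $d=2n+3$, then the last of these groups has dimension $\kappa_{n-1,1}(A,L)\ge\frac dn\binom{2n-4}{n-3}$.
\item $K_{p,2}(A,L)\neq 0$ if and only if $\lceil d/3\rceil-2\le p\le d-2$.
\end{enumerate}
\end{theorem}

For instance, when $d\ge 11$, the first nonzero $\kappa_{p,2}(A,L)$ equals
$$
3(p+1),\qquad d(p+1),\qquad d(2p^2+p+3)/2
$$
for $d=3p+6$, $3p+5$, $3p+4$, respectively. Together with (\ref{eq:euler}), the theorem gives every Betti number except those of degree $n$ with $2d/5\le n\le (d-3)/2$. In those degrees we prove that both entries are nonzero, but we do not find their values. There is no such degree when $d\le14$ or $d=16,18$.

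By semicontinuity, the nonvanishing in (2) holds on every abelian surface of type $(1,d)$. The usual source of classes in $K_{n-1,1}$ is a stable rank two bundle with determinant $L$ and Euler characteristic $n+2$. Bogomolov's inequality allows such a bundle only when $d\ge 2n+4$. Thus for odd $d$ the last linear syzygies need a different construction.

\medskip

Park \cite[Section 4]{Park} noticed that the tangent developable surface $T$ of an elliptic normal curve of degree $d$ has the Hilbert polynomial of $A$. Supported by computer calculations, he predicted in \cite[Remark 4.6]{Park} that $K_{p,1}(T,\sO_T(1))=0$ for $p\ge\lfloor (d-3)/2\rfloor$ and that $K_{p,2}(T,\sO_T(1))=0$ for $p\le\lfloor (d-7)/3\rfloor$. Both predictions are correct and sharp.

\begin{theorem}\label{thm:T}
Let $T\subseteq\nP^{d-1}$ be the tangent developable surface of any elliptic normal curve of degree $d\ge8$. Then the assertions $(1)$, $(2)$, $(3)$ of Theorem \ref{thm:A} hold for $(T,\sO_T(1))$.
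\end{theorem}

As in \cite{AFPRW,Park}, we reduce the syzygies of $T$ to the cohomology of a vector bundle on a projective space, defined by a Wahl map. Our bundle is the restriction of a bundle $\sQ$ on the symmetric product of the elliptic curve, built from the \emph{quasi-invariants} of Chalykh--Veselov \cite{CV}. The formula in (1) comes from a Kodaira type vanishing theorem for quasi-invariants.

Semicontinuity then bounds the Betti numbers of $A$ from above. The main difficulty is to show that the two rows do not cancel each other under deformation. Using theta functions, we deform $\sQ$ and all its exterior powers as sheaves of vector spaces, together with the cup product action of the first cohomology of the curve. Iterated cup products carry a syzygy into a group that vanishes, while they still detect its obstruction.

Section \ref{sec:prelim} introduces these bundles. Theorem \ref{thm:T} is proved in Section \ref{sec:T} and Theorem \ref{thm:A} in Section \ref{sec:A}. All sheaves are taken in the analytic topology.

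\section{Preliminaries}\label{sec:prelim}

\subsection{Syzygies}
Both $T$ and a general $A$ satisfy $h^0(\sO(m))=dm^2$ for $m\ge1$, and $K_{p,q}=0$ for $q\ge3$ apart from $\kappa_{d-3,3}=1$. For $T$ this is \cite[Theorem 1.3, Proposition 4.3 and Corollary 4.5]{Park}, where it is also shown that $K_{0,2}=0$. For $A$ it follows from the same duality argument. This gives (\ref{eq:euler}). Once we know that $K_{p,1}=0$ for $p\ge d-1$, it also gives $\kappa_{d-2,2}=2$ and $K_{p,2}=0$ for $p>d-2$. The case $n=2$ of both theorems follows, using semicontinuity for $A$, since $\kappa_{1,1}=d(d-7)/2>0$. From now on, $n\ge3$ and $r:=n-1$.

Let $\bS:=\nC^n/\nC(1,\dots,1)$ be the standard representation of $\fS_n$. For a polarized variety $(X,L)$, put $V:=H^0(X,L)$. Let $J\subseteq V^{\otimes n}$ consist of the tensors killed by the multiplication map $V\otimes V\to H^0(X,L^2)$ in every pair of factors. The Koszul cycles in $V\otimes\wedge^{n-1}V$ form the space $(J\otimes\nC^n\otimes\sgn)^{\fS_n}$, and the boundaries form $\wedge^nV=(J\otimes\sgn)^{\fS_n}$. Hence
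\begin{equation}\label{eq:J}
K_{n-1,1}(X,L)=(J\otimes\bS\otimes\sgn)^{\fS_n}.
\end{equation}
A quadric contains the tangent surface of a curve $C$ exactly when the corresponding symmetric section on $C\times C$ vanishes to order four along the diagonal.

\subsection{Projective spaces}
Let $P$ be a projective space of dimension $r\ge2$. Put $W:=H^0(\sO_P(1))$ and $\Omega:=\Omega^1_P$. The Euler sequence gives
\begin{equation}\label{eq:sym}
0\to S^t\Omega(m)\to S^tW\otimes\sO_P(m-t)\to S^{t-1}W\otimes\sO_P(m-t+1)\to0 .
\end{equation}
By Bott's theorem, the only nonzero cohomology groups of $S^t\Omega(m)$ are
\begin{equation}\label{eq:bott}
H^0\ \text{ for } m\ge2t,\qquad H^1\ \text{ for } t-1\le m\le 2t-2,\qquad H^r\ \text{ for } m\le t-r-1 .
\end{equation}

\subsection{Quasi-invariants}
Let $E=\nC/\Lambda$ be an elliptic curve, and let $\pi\colon E^n\to E_n$ be the quotient by $\fS_n$. In this subsection $n\ge2$ is allowed. We use flat coordinates $x_1,\dots,x_n$, and we put $\Delta_{ab}:=\{x_a=x_b\}$ and $D_{ab}:=(\partial_a-\partial_b)/2$. Let $\sI\subseteq\sO_{E^n}$ be the sheaf of functions $f$ such that $D_{ab}f$ vanishes on $\Delta_{ab}$ for all $a\neq b$. Polynomials with this property are the quasi-invariants of multiplicity one. Etingof--Ginzburg \cite{EG} proved that the quasi-invariants of a finite Coxeter group form a free module over the invariants. So for every $\fS_n$-equivariant local system $\bV$ on $E^n$, the sheaf
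$$
\sQ(\bV):=\pi_*(\sI\otimes\bV)^{\fS_n}
$$
is a vector bundle on $E_n$.

For a line bundle $B$ on $E$, let $B_{(n)}$ be the descent of $B^{\boxtimes n}$ to $E_n$. Let $\sO(-\delta)$ be the sheaf of alternating functions. Then $\pi^*\delta=\sum\Delta_{ab}$, $\omega_{E_n}=\sO(-\delta)$, and $\sQ(\sgn)=\sO(-3\delta)$.

Near a general point of $\Delta_{ab}$, the bundle $\sQ(\bV)$ is spanned by the $(+1)$-eigenvectors of the transposition and by $(x_a-x_b)^3$ times its $(-1)$-eigenvectors. A map of vector bundles that is bijective in codimension one is bijective. Therefore
\begin{equation}\label{eq:dual}
\sQ(\bV)^\vee=\sQ(\bV^\vee\otimes\sgn)(3\delta).
\end{equation}
For the same reason, $\wedge^i\sQ(\bV)=\sQ(\wedge^i\bV)$ whenever transpositions act as reflections.

The integral basis below is known; see \cite{BM,AEFY}.

\begin{lemma}\label{lem:basis}
The equivariant quasi-invariant polynomial maps $\nC^n\to\bS$ have a basis over the symmetric polynomials consisting of
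$$
\Big(\int_0^{x_i}z^k\prod_{j=1}^n(z-x_j)\,dz\Big)_{1\le i\le n}\quad\text{for } 0\le k\le n-2 .
$$
\end{lemma}

\begin{proof}
The difference of the entries $a$ and $b$ is divisible by $(x_a-x_b)^3$, so these maps are quasi-invariant. They are generically independent, because a nonzero polynomial of degree at most $2n-1$ cannot have $n$ double roots. Their determinant has degree $3\binom n2$. The determinant of any $n-1$ equivariant quasi-invariant maps is divisible by $\prod_{a<b}(x_a-x_b)^3$, so Cramer's rule finishes the proof.
\end{proof}

\begin{lemma}\label{lem:kodaira}
Let $\bV$ be a representation of $\fS_n$, and let $B$ be a line bundle on $E$ with $\deg B>2n$. Then $H^q(E_n,\sQ(\bV)\otimes B_{(n)})=0$ for $q>0$.
\end{lemma}

\begin{proof}
The line bundle $M:=B_{(n)}(-2\delta)$ is ample, since the Hermitian form of $\pi^*M$ is a positive multiple of $\deg B\cdot\sum|x_a|^2-2\sum_{a<b}|x_a-x_b|^2$. By (\ref{eq:dual}) and Serre duality, it is enough to show that $H^q(\pi_*\sI\otimes M^{-1})=0$ for $q<n$. We do this by resolving $\sI$.

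A set partition $\mu$ of $\{1,\dots,n\}$ determines a Young subgroup $\fS_\mu$ and a partial diagonal $Z_\mu\subseteq E^n$, of codimension $c(\mu)$. Let $\fh_\mu\subseteq\nC^n$ be the orthogonal complement of the tangent space of $Z_\mu$. Let $I_\mu\subseteq\nC[\fh_\mu]$ be the quasi-invariants of $\fS_\mu$. By induction on $c=c(\mu)$, we construct graded $\nC[\fh_\mu]^{\fS_\mu}$-modules $C_\mu$ of finite length and exact complexes
\begin{equation}\label{eq:cousin}
0\to I_\mu\to X^0\to\dots\to X^{c}=C_\mu\to0,\qquad X^i=\bigoplus_{\nu}\nC[\fh_\mu\cap\fh_\nu^\perp]\otimes C_\nu ,
\end{equation}
where $\nu$ runs over the refinements of $\mu$ with $c(\nu)=i$.

For $c=0$, take $C_\mu=\nC$. For $c>0$, the maps already constructed for the proper refinements of $\mu$ define the complex up to $X^{c-1}$. At a nonzero point of $\fh_\mu$ with stabilizer $\fS_\nu$, it is locally the complex for $\nu$ with parameters. So its homology has finite length. Moreover, $I_\mu$ has depth $c$ and $X^i$ has depth $c-i$. By the acyclicity lemma of Peskine--Szpiro \cite{PS}, the complex is exact except at $X^{c-1}$. We let $C_\mu$ be the cokernel there.

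A neighborhood of $Z_\mu$ in $E^n$ is a neighborhood of $Z_\mu\times 0$ in $Z_\mu\times\fh_\mu$. So the complexes (\ref{eq:cousin}) give an $\sO_{E_n}$-linear resolution of $\pi_*\sI$ whose $i$-th term is $\bigoplus_{c(\mu)=i}\pi_*(\sO_{Z_\mu}\otimes C_\mu)$. The grading of $C_\mu$ filters each summand by copies of $\pi_*\sO_{Z_\mu}$. As $Z_\mu$ is an abelian variety of dimension $n-i$, we have $H^q(Z_\mu,\pi^*M^{-1})=0$ for $q<n-i$. The lemma follows.
\end{proof}

\subsection{Two vector bundles}
Put $U:=\operatorname{Hom}(\Lambda,\nC)=H^1(E,\nC)$. Let $\bL$ be the equivariant local system on $E^n$ with fiber $\bS\oplus U$, on which $\lambda\in\Lambda^n$ acts by $(v,\eta)\mapsto(v+(\eta(\lambda_i))_i,\eta)$. Put $\sQ:=\sQ(\bS)$ and $\sH:=\sQ(\bL)$, so that
$$
0\to\sQ\to\sH\to U\otimes\sO_{E_n}\to0 .
$$
Let $P=|B|$ be a fiber of the Abel--Jacobi map $a\colon E_n\to\Pic^n(E)$. Put
$$
K:=\sQ|_P,\qquad G:=\sH|_P,\qquad W=H^0(B)^\vee,\qquad F:=H^0(B^2)^\vee .
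$$
The dual of the Wahl map $u\wedge v\mapsto uv'-u'v$ is a map $F\to\wedge^2W=H^0(\Omega(2))$.

\begin{lemma}\label{lem:pres}
There are exact sequences
$$
0\to G\to F\otimes\sO_P(-2)\to\Omega\to0\quad\text{and}\quad 0\to K\to F\otimes\sO_P(-2)\to Y\to0,
$$
where $Y=\Omega\oplus(U\otimes\sO_P)$. In particular, $\det K=\det G=\sO_P(-3n)$.
\end{lemma}

\begin{proof}
Let $\sD\subseteq E\times E_n$ be the universal divisor, and let $p$ be the projection to $E_n$. Differentiation along $E$ gives a map
\begin{equation}\label{eq:dR}
R^1p_*\sO(-2\sD)\to R^1p_*\omega_E(-\sD).
\end{equation}
On $P$ this is a map $F\otimes\sO_P(-2)\to W\otimes\sO_P(-1)$. Its transpose at $[u]$ is $v\mapsto\pm(uv'-u'v)$, whose kernel is $\nC u$. So its image is $\Omega$. We identify the kernel of (\ref{eq:dR}) with $\sH$.

Work near $D_0\in E_n$. Cover $E$ by a union $E'$ of disjoint discs around the points of $D_0$, with chosen lifts to $\nC$, and the complement $E''$ of smaller closed discs. Let $(h,\eta)$ be a section of $\sH$. By Lemma \ref{lem:basis} applied in each disc, there is a function $f$ on $E'$ with $f(x_i)=h_i$ and $df\in\omega_E(-\sD)$. It is unique up to constants and $\sO(-2\sD)$. Let $g$ be a primitive of a differential of the second kind with periods $\eta$ and poles on $D_0$. Then $f-g$ is a \v Cech cocycle whose class lies in the kernel of (\ref{eq:dR}), and this class is independent of the choices.

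Conversely, let $\phi$ be a cocycle with $d\phi=\alpha-\beta$, where $\alpha$ and $\beta$ are sections of $\omega_E(-\sD)$ over $E'$ and $E''$. These are unique. The form $\beta$ has no periods around the discs, so it defines some $\eta$ and has a multivalued primitive $g$. Then $f=\phi+g$ extends to $E'$, and $(f(x_i)_i,\eta)$ is a section of $\sH$. The two constructions are inverse to each other.

Finally, $Y:=(F\otimes\sO_P(-2))/K$ is an extension of $\Omega$ by $U\otimes\sO_P$. It splits because $H^1(T_P)=0$.
\end{proof}

For $j+s=2n$, Serre duality reads
\begin{equation}\label{eq:serre}
H^q(\wedge^iK(j))^\vee=H^{r-q}(\wedge^{r-i}K(s)),\qquad H^q(\wedge^iG(j))^\vee=H^{r-q}(\wedge^{r+2-i}G(s)).
\end{equation}
Lemma \ref{lem:pres} gives resolutions
\begin{equation}\label{eq:res}
0\to\wedge^lK(s)\to C^0\to\dots\to C^l\to0,\qquad C^t=\wedge^{l-t}F\otimes S^tY(s-2l+2t).
\end{equation}
The same holds for $\wedge^lG(s)$, with $\Omega$ in place of $Y$.

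\begin{lemma}\label{lem:descent}
Let $\sE$ be an exterior power of $\sQ$ or $\sH$. Let $M$ be $L'_{(n)}$ or $L'_{(n)}(-\delta)$, where $\deg L'=e>0$. Then $M|_P$ is $\sO_P(e)$ or $\sO_P(e-n)$, respectively, and
$$
h^q(E_n,\sE\otimes M)=\frac en\,h^q(P,\sE\otimes M|_P).
$$
The same factor $e/n$ relates the ranks of maps induced by translation equivariant morphisms or extensions.
\end{lemma}

\begin{proof}
The discriminant in $|B|$ has degree $2n$, so $\sO(\delta)|_P=\sO_P(n)$. The translation map $E\times P\to E_n$ is the base change of $a$ by an isogeny of degree $n^2$. The bundle $\sE$ is translation equivariant, since diagonal elements of $\Lambda^n$ act trivially on $\bS\oplus U$. So $\sE\otimes M$ pulls back to $M_0\boxtimes(\sE\otimes M)|_P$ with $\deg M_0=ne$. Thus $R^qa_*(\sE\otimes M)$ pulls back to $M_0\otimes H^q(P,\sE\otimes M|_P)$. It has slope $e/n$ and no $H^1$. The same is true of the kernels and images of equivariant maps, and the Leray spectral sequence gives the result.
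\end{proof}

\section{Proof of Theorem \ref{thm:T}}\label{sec:T}

Let $E$ be embedded by a line bundle $L_E$ of degree $d$. Put
$$
N:=(L_E)_{(n)}(-\delta),\qquad j:=d-n,\qquad s:=2n-j=3n-d .
$$
Let $\sJ_1$ be the sheaf of sections $f$ of $L_E^{\boxtimes n}$ such that $f$ and $D_{ab}^2f$ vanish on every $\Delta_{ab}$. Locally $\sJ_1=\sigma\sI$, where $\sigma$ is an alternating section generating $N$. Hence
\begin{equation}\label{eq:J1}
\pi_*(\sJ_1\otimes\bV\otimes\sgn)^{\fS_n}=\sQ(\bV)\otimes N .
\end{equation}

\begin{lemma}\label{lem:betti}
We have $K_{n-1,1}(T,\sO_T(1))=H^0(\sQ\otimes N)$, and its dimension is $\frac dn h^0(K(j))$. If $j\ge1$, then $\kappa_{n-2,2}(T,\sO_T(1))=h^1(\sQ\otimes N)=\frac dn h^1(K(j))$.
\end{lemma}

\begin{proof}
For $T$ we have $J=H^0(\sJ_1)$, so the first assertion follows from (\ref{eq:J}), (\ref{eq:J1}) and Lemma \ref{lem:descent}. For $j\ge1$, Lemma \ref{lem:pres} shows that $H^q(K(j))=0$ for $q\ge2$ and that
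$$
\chi(K(j))=2n\binom{d-3}{n-1}-n\binom{d-2}{n-1}-\binom{d-1}{n-1}.
$$
Multiplying by $d/n$ gives the right side of (\ref{eq:euler}).
\end{proof}

\begin{lemma}\label{lem:van}
$H^0(K(m))=0$ for $m\le n+2$.
\end{lemma}

\begin{proof}
Suppose that $H^0(K(n+2))\ne0$, and let $\deg L'=n+2$. By Lemma \ref{lem:descent}, the bundle $\sQ\otimes L'_{(n)}$ has a nonzero section. We view it as an equivariant quasi-invariant tuple $h=(h_1,\dots,h_n)$ in $H^0(L')^{\otimes n}$ with $\sum h_i=0$. Let $w$ be the order of $h$ along the small diagonal. Write the degree $w$ part of its Taylor series at $(t,\dots,t)$ as $\sum_{|\alpha|=w}h_\alpha(t)x^\alpha$. Each $h_\alpha$ is a tuple of sections of $L'^n$, which has degree $n(n+2)$.

For general $t$, the derivatives of order at most $n+1$ at $t$ span $H^0(L')^\vee$. So if some $\alpha_i>n+1$, then $h_\alpha(t)$ is a combination of Taylor coefficients of order less than $w$, and it vanishes.

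Now let $t$ be one of the $(n+2)^2$ points with $L'\cong\sO_E((n+2)t)$. There the derivative of order $n+1$ is a combination of the derivatives of lower order. So if some $\alpha_i=n+1$, then $h_\alpha$ vanishes at all these points. As $(n+2)^2>n(n+2)$, it vanishes identically.

Thus for general $t$, the leading part of $h$ is a nonzero polynomial tuple of degree at most $n$ in each variable. After multiplication by $\prod_{a<b}(x_a-x_b)$, it has degree at most $2n-1$ in each variable. By (\ref{eq:J}), it defines a nonzero class in $K_{n-1,1}$ of the tangent surface of the rational normal curve of degree $2n-1$. This group is zero by the theorem of \cite{AFPRW}; see \cite[Theorem 1.1 and Remark 3.4]{Park}.
\end{proof}

\begin{lemma}\label{lem:G}
If $j\ge n+3$, then $H^q(\wedge^3G(j))=0$ for $q>0$, and the map $H^0(\wedge^3G(j))\to H^0(K(j))$ induced by $\wedge^3G\to K\otimes\wedge^2U$ is nonzero. For $j=n+3$, its rank is $\binom{2n-4}{n-3}$.
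\end{lemma}

\begin{proof}
Here $s\le r-2$. The terms of the resolution of $\wedge^{r-1}G(s)$ are sums of bundles $S^t\Omega(m)$ with $m\le2t-r$. By (\ref{eq:bott}), none has $H^0$, and $H^1$ can occur only for $t=r-1$. So $\wedge^{r-1}G(s)$ has cohomology only in degree $r$, and (\ref{eq:serre}) gives the vanishing.

Let $j=n+3$. Then $m=2t-r$, so no term has $H^r$ either. By (\ref{eq:sym}),
$$
H^0(\wedge^3G(j))^\vee=H^1(S^{r-1}\Omega(r-2))=S^{n-3}W ,
$$
which has dimension $\binom{2n-4}{n-3}$. The kernel of $\wedge^3G\to K\otimes\wedge^2U$ is an extension of $\wedge^2K\otimes U$ by $\wedge^3K$. So the map in question is injective provided that $H^r(\wedge^lK(r-2))=0$ for $l\le r-2$. In (\ref{eq:res}), the only possible contribution to this group is $H^r(C^0)$. It vanishes because $r-2-2l>-r-1$.

For larger $j$, multiply by forms on $P$.
\end{proof}

Regard the elements of $F$ as $\mathrm{SL}_2$-invariant quadrics in the symmetric algebra of $W\otimes\nC^2$, through the map $F\to\wedge^2W\otimes\wedge^2\nC^2$.

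\begin{lemma}\label{lem:koszul}
If $0\le 2s<n$, then the Koszul complex
$$
\dots\to\wedge^2F\otimes S^{s-4}(W\otimes\nC^2)\to F\otimes S^{s-2}(W\otimes\nC^2)\to S^s(W\otimes\nC^2)
$$
is exact except at the last term.
\end{lemma}

\begin{proof}
We may assume that $s\ge2$. The dual of the $t$-th term consists of the sections of $(B\otimes\nC^2)^{\boxtimes(s-2t)}\boxtimes(B^2)^{\boxtimes t}$ on $E^{s-2t}\times E^t$ that are symmetric in the first group of variables and alternating in the second. The dual differential applies $D_{ab}$ to two variables of the first group, contracts the two factors $\nC^2$, restricts to $\Delta_{ab}$, and antisymmetrizes.

Push these sheaves forward to $E_s$ by $(x,z)\mapsto\sum x_a+2\sum z_b$. The differential is $\sO_{E_s}$-linear, because symmetric functions are quasi-invariant. We obtain a complex of coherent sheaves without higher cohomology, whose complex of global sections is the dual Koszul complex. The kernel of its first map is $\sQ((\nC^2)^{\otimes s})\otimes B_{(s)}$. This bundle has no higher cohomology by Lemma \ref{lem:kodaira}, since $\deg B=n>2s$. So it suffices to show that the complex of sheaves is a resolution.

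This can be checked on completions. Let $u=\sum u_mz^m$ and $v=\sum v_mz^m$ have indeterminate coefficients. At a point $sx\in E_s$, the completed complex is dual to the degree $s$ part of the Koszul complex on the coefficients of $uv'-u'v$. At other points it is a completed tensor product of complexes of this kind. We claim that these coefficients form a regular sequence. Consider the first $m$ of them. The locus where $\min(\operatorname{ord}u,\operatorname{ord}v)=k$ has codimension $2k$. If $2k<m$, then on this locus the equations say that $v/u$ or $u/v$ is constant modulo $z^{m-2k+1}$, which imposes $m-2k$ further conditions. So the first $m$ coefficients define a locus of codimension $m$, as claimed.
\end{proof}

By (\ref{eq:serre}), the resolution (\ref{eq:res}) with $l=r-1$ gives a map
$$
\psi_s\colon H^0(S^{r-1}Y(s))\longrightarrow H^{r-1}(\wedge^{r-1}K(s))=H^1(K(j))^\vee .
$$

\begin{lemma}\label{lem:edge}
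$(1)$ If $s<0$, then $H^1(K(j))=0$.\\
$(2)$ If $0\le 2s<n$, then $\psi_s$ is surjective, and
$$
h^1(K(j))=\sum_{b=0}^{\lfloor s/2\rfloor}(n-1-b)(c_{s-b,b}-c_{s-b+1,b-1}).
$$
$(3)$ If $0\le s\le 2n-2$, then $\psi_s\ne0$.
\end{lemma}

\begin{proof}
Put $l=r-1$, and consider the spectral sequence $H^q(C^t)\Rightarrow H^{t+q}(\wedge^lK(s))$. By (\ref{eq:bott}), only the rows $q=0,1$ affect total degree $l$. If $s<0$, then $H^0(C^l)=H^1(C^{l-1})=0$. This proves (1).

For (2), filter $C^\bullet$ by the degree in $U$. The graded pieces are $S^{l-b}U$ tensored with the resolution of $\wedge^bG(s)$, for $0\le b\le l$, each ending in position $l$. The complex of Lemma \ref{lem:koszul} is bigraded by the torus of $\mathrm{GL}_2$. Consider on it the $\mathfrak{sl}_2$-operator from bidegree $(s-b,b)$ to bidegree $(s-b+1,b-1)$. By (\ref{eq:sym}), the rows $q=0$ and $q=1$ for $\wedge^bG(s)$ are the kernel and the cokernel of this operator. By complete reducibility and Lemma \ref{lem:koszul}, both are exact except at the last term. The last cohomology group of the row $q=0$ has dimension $c_{s-b,b}-c_{s-b+1,b-1}$ if $2b\le s$, and it is zero otherwise.

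It follows that the rows $q=0,1$ of $C^\bullet$ are exact except in position $l$. So $H^l(\wedge^lK(s))$ is the cokernel of $H^0(C^{l-1})\to H^0(C^l)$. As $\dim S^{l-b}U=n-1-b$, we get (2).

The module $\bigoplus_mH^1(K(m))$ is a quotient of $\bigoplus_mH^0(Y(m))$, so it is generated in degrees at most two. Thus $S^sW\otimes H^1(K(j))\to H^1(K(2n))$ is surjective for $2\le j\le 2n$, and the target is nonzero by (2). Dually, multiplication by some form of degree $s$ is nonzero on $H^l(\wedge^lK)=\operatorname{im}\psi_0$. It maps this space into $\operatorname{im}\psi_s$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
We apply Lemma \ref{lem:betti}. Assertion (1) is Lemma \ref{lem:edge} (2), because $2s<n$ means $n<2d/5$. Assertion (2) follows from Lemmas \ref{lem:van} and \ref{lem:G}. Assertion (3) follows from Lemma \ref{lem:edge} (1) and (3), together with $H^1(K(1))=U\otimes W\ne0$.
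\end{proof}

\begin{remark}
For a curve of genus $g$ and $\deg L\ge4g+3$, \cite[Remark 4.6]{Park} suggests that the tangent surface has $K_{p,1}=0$ for $p\ge\lfloor(\deg L-3g)/2\rfloor$. This can fail for every $g\ge3$. Let the curve be hyperelliptic, and let $L$ be the pull-back of $\sO_{\nP^1}(2g+2)$. By (\ref{eq:J}), pulling back embeds $K_{g,1}$ of the tangent surface of the rational normal curve of degree $2g+2$ into the group in question. The former is nonzero, since the Betti table of that surface is the one of a general canonical curve of genus $2g+2$ \cite{AFPRW}. However, $g\ge\lfloor(g+4)/2\rfloor$.
\end{remark}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Let $\Lambda=\nZ+\tau\nZ$. We identify $V=H^0(L_E)$ with the space of entire functions $f$ satisfying $f(z+1)=f(z)$ and $f(z+\tau)=e^{-\pi id\tau-2\pi idz}f(z)$. Fix $\tau'$ with large imaginary part, and put $\gamma:=\pi i\tau'$. For small $\epsilon$, let $A_\epsilon$ be the quotient of $\nC^2$ by the lattice generated by $(1,0)$, $(0,1)$, $(\tau,d\epsilon)$ and $(\epsilon,\tau')$. It carries a line bundle $L_\epsilon$ of type $(1,d)$ whose sections are
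$$
\widehat f(z,w)=\sum_{l\in\nZ}e^{\gamma l^2+2\pi ilw}f(z+\epsilon l)\quad\text{for } f\in V .
$$
As $\tau,\tau',\epsilon$ vary, these surfaces fill an open subset of the Siegel space. So it suffices to prove the theorem for $A_\epsilon$ with $\epsilon\ne0$ small.

For $\iota=0,1$, put $\Theta_\iota(u):=\sum_{k\equiv\iota\ (2)}e^{\gamma k^2/2+ku}$. Expanding a product in $w$, we see that $f\in V\otimes V$ maps to zero in $H^0(L_\epsilon^2)$ if and only if $\Theta_0(\epsilon D_{12})f$ and $\Theta_1(\epsilon D_{12})f$ vanish on the diagonal. As $\operatorname{Im}\tau'\to\infty$, we have $\Theta_0\to1$ and $e^{-\gamma/2}\Theta_1\to2\cosh u$. So the span of $\Theta_0$ and $\Theta_1$ has a basis
$$
\varphi_0=1+O(u^4),\qquad\varphi_1=u^2+O(u^4).
$$
Let $\sJ_k$ be the sheaf of sections $f$ of $L_E^{\boxtimes n}\otimes\nC[\epsilon]/(\epsilon^k)$ such that
$$
\Phi_{ab}(f):=\big(\varphi_0(\epsilon D_{ab})f,\ \epsilon^{-2}\varphi_1(\epsilon D_{ab})f\big)\big|_{\Delta_{ab}}=0\quad\text{for all } a\ne b .
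$$
Here we use the same lift to $\nC$ for $x_a$ and $x_b$. The choice does not matter, because the factor of automorphy then depends only on $x_a+x_b$. For $k=1$ we recover the sheaf of Section \ref{sec:T}.

\begin{lemma}\label{lem:flat}
The sequence $0\to\sJ_1\xrightarrow{\ \epsilon^k\ }\sJ_{k+1}\to\sJ_k\to0$ is exact for $k\ge1$.
\end{lemma}

\begin{proof}
Only surjectivity needs proof. The divisors with at most $n-3$ distinct points have codimension three in $E_n$. Let $\jmath$ be the inclusion of the complement of this locus. By Hartogs' theorem, $\jmath_*\jmath^*\pi_*\sJ_k=\pi_*\sJ_k$. Since $\pi_*\sJ_1$ is locally free, Scheja's extension theorem \cite{Scheja} gives $R^1\jmath_*\jmath^*\pi_*\sJ_1=0$. So it is enough to treat the points of $E^n$ where one pair, two disjoint pairs, or one triple of coordinates coincide.

The map $\Phi_{ab}$ has the right inverse $(g_0,g_1)\mapsto g_0+(x_a-x_b)^2g_1/2$, where $g_0,g_1$ are extended so as to be killed by $D_{ab}$. This gives a projector onto its kernel, and the projectors for disjoint pairs commute. This settles the first two cases.

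Suppose that $x_1=x_2=x_3$. We work on the plane $\fh=\{x_1+x_2+x_3=0\}$, treating the remaining directions as parameters. Put $\xi_a:=\partial_a-(\partial_1+\partial_2+\partial_3)/3$. For $\{a,b,c\}=\{1,2,3\}$, the vector field $\xi_a$ is tangent to $\Delta_{bc}$, and $D_{bc}=(\xi_b-\xi_c)/2$. Let $\Phi$ be the direct sum of the three maps $\Phi_{bc}$, and let $\Phi^0$ be its reduction modulo $\epsilon$.

On $\nC[\fh]$, the kernel of $\Phi^0$ is $\prod_{a<b}(x_a-x_b)$ times the quasi-invariants of $\fS_3$. By Lemma \ref{lem:basis}, these have a basis over the invariants in degrees $0,4,4,5,5,9$. So the cokernel of $\Phi^0$ has Hilbert series
$$
\frac{3(1+t^2)}{1-t}-\frac1{(1-t)^2}+\frac{t^3(1+2t^4+2t^5+t^9)}{(1-t^2)(1-t^3)}=2+t+3t^2+3t^3+t^4+t^5+t^7 .
$$
Its dual is the space of polynomial relations
\begin{equation}\label{eq:rel0}
\sum_a\big(\alpha_a(\xi_a)+\beta_a(\xi_a)D_{bc}^2\big)=0,
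\end{equation}
which therefore has dimension $12$. A relation acts on the target of $\Phi^0$ by applying $\alpha_a(\xi_a)$ and $\beta_a(\xi_a)$, summing, and restricting to the origin of $\fh$. The common kernel of these functionals is the image of $\Phi^0$, also for convergent germs with parameters. Indeed, the Taylor polynomials are covered by the graded statement. Data on one diagonal that vanish to high order at the origin are the image of a multiple of the cubes of the equations of the other two.

We show that all the relations (\ref{eq:rel0}) deform. Put $\vartheta(u):=\sum_le^{\gamma l^2+lu}$. Let $\Pi$ be the span of the pairs of functions
$$
p_w(\xi):=\big(\vartheta(w+\xi)\,\Theta_\iota(w-\xi/2)\big)_{\iota=0,1}\quad\text{for } w\in\nC .
$$
For any pair $p=(p^0,p^1)$, put $\langle p\rangle_a:=\sum_\iota p^\iota(\xi_a)\Theta_\iota(D_{bc})$. Multiplying out the series gives
$$
\langle p_w\rangle_a=\vartheta(w+\xi_1)\vartheta(w+\xi_2)\vartheta(w+\xi_3)\quad\text{for every } a.
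$$
As functions of $w$, these products span the theta functions of order three. So $\dim\Pi\ge3$. For all $p\in\Pi$ we have
\begin{equation}\label{eq:rel}
\langle p\rangle_1-\langle p\rangle_2=0,\quad\langle p\rangle_1-\langle p\rangle_3=0,\quad\sum_a\langle\xi p\rangle_a=0,\quad\sum_a\langle\partial_\xi p\rangle_a=0 .
\end{equation}
The third identity holds because $\sum\xi_a=0$. The fourth follows from the product rule and $\partial_\xi p_w=\frac32(\vartheta'\Theta_\iota)_\iota-\frac12\partial_wp_w$. Each $p\in\Pi$ satisfies $p(\xi+4\pi i)=p(\xi)$ and $p(\xi+4\gamma)=e^{-6\gamma-3\xi}p(\xi)$. So $\xi p+\partial_\xi\tilde p=0$ with $p,\tilde p\in\Pi$ forces $p=\tilde p=0$. Hence (\ref{eq:rel}) provides at least $12$ independent power series relations
$$
\sum_a\big(\alpha_a(\xi_a)\varphi_0(D_{bc})+\beta_a(\xi_a)\varphi_1(D_{bc})\big)=0 .
$$
Shift the degree of $\beta_a$ by two. Then the initial forms of these relations are relations (\ref{eq:rel0}), and they span all of them. Substituting $\epsilon\xi$ for $\xi$ and dividing by a power of $\epsilon$, we see that every functional (\ref{eq:rel0}) extends to a functional that kills the image of $\Phi$.

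Now extend a germ of $\sJ_k$ arbitrarily to a germ $f$ modulo $\epsilon^{k+1}$. Then $\Phi(f)=\epsilon^kg$, and $g$ is killed by all the functionals (\ref{eq:rel0}). So $g=\Phi^0(f')$ for some $f'$, and $f-\epsilon^kf'$ lies in $\sJ_{k+1}$.
\end{proof}

Put $\sS_k(\bV):=\pi_*(\sJ_k\otimes\bV\otimes\sgn)^{\fS_n}$. This functor is exact in $\bV$. By Lemma \ref{lem:flat} and (\ref{eq:J1}), there are exact sequences
\begin{equation}\label{eq:S}
0\to\sQ(\bV)\otimes N\to\sS_{k+1}(\bV)\to\sS_k(\bV)\to0 .
\end{equation}
By (\ref{eq:J}), the group $K_{n-1,1}(A_\epsilon,L_\epsilon)$ is cut out in a fixed finite dimensional space by linear equations that are holomorphic in $\epsilon$. The solutions modulo $\epsilon^k$ form $H^0(\sS_k(\bS))$. So for small $\epsilon\ne0$,
\begin{equation}\label{eq:lift}
\kappa_{n-1,1}(A_\epsilon,L_\epsilon)=\dim\bigcap_kI_k,\quad\text{where } I_k:=\operatorname{im}\big(H^0(\sS_k(\bS))\to H^0(\sQ\otimes N)\big).
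\end{equation}
Let $O_k\subseteq H^1(\sQ\otimes N)$ be the image of the connecting map of (\ref{eq:S}) for $\bV=\bS$, and put $O_0:=0$. These subspaces increase with $k$, and $I_k/I_{k+1}\cong O_k/O_{k-1}$. Put $O:=\bigcup O_k$. Then (\ref{eq:euler}) and Lemma \ref{lem:betti} give, for $j\ge1$,
\begin{equation}\label{eq:obs}
\kappa_{n-2,2}(A_\epsilon,L_\epsilon)=\dim H^1(\sQ\otimes N)/O .
\end{equation}

\begin{lemma}\label{lem:obs}
If $0\le s\le n-3$, then $\dim H^1(\sQ\otimes N)/O\ge\frac dn\rank\psi_s$.
\end{lemma}

\begin{proof}
A nonzero $\eta\in U$ defines a subsystem $\bL_\eta\subseteq\bL$ containing $\bS$, and exact sequences
$$
0\to\wedge^{m+1}\bS\to\wedge^{m+1}\bL_\eta\to\wedge^m\bS\to0 .
$$
They give connecting maps $\partial_\eta\colon H^q(\sS_k(\wedge^m\bS))\to H^{q+1}(\sS_k(\wedge^{m+1}\bS))$, which commute up to sign with the connecting maps of (\ref{eq:S}). For $k=1$, the map $\partial_\eta$ is the product with the extension class $[\eta]\in H^1(\sQ)$.

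Put $l:=\lfloor s/2\rfloor$ and $i:=r-l$. By (\ref{eq:bott}), the terms of the resolution (\ref{eq:res}) of $\wedge^lK(s)$ have no higher cohomology. So $H^{l+1}(\wedge^lK(s))=0$, and (\ref{eq:serre}) gives $H^{i-1}(\wedge^iK(j))=0$. By Lemma \ref{lem:descent} and (\ref{eq:S}), it follows that
$$
H^{i-1}(\sS_k(\wedge^i\bS))=0\quad\text{for all } k.
$$
Thus $\partial_\eta^{i-1}$ kills $H^0(\sS_k(\bS))$, and hence it kills $O$. In other words, $O$ lies in the kernel of
$$
H^1(\sQ\otimes N)\longrightarrow\operatorname{Hom}\big(S^{i-1}U,\ H^i(\wedge^i\sQ\otimes N)\big).
$$
By Lemma \ref{lem:descent} and (\ref{eq:serre}), the rank of this map is $d/n$ times the rank of the product map
\begin{equation}\label{eq:prod}
S^{i-1}U\otimes H^l(\wedge^lK(s))\longrightarrow H^{r-1}(\wedge^{r-1}K(s)).
\end{equation}

The complexes (\ref{eq:res}) form a differential graded algebra. So the maps $H^0(S^tY(m))\to H^t(\wedge^tK(m))$ are multiplicative up to sign, and they send $\eta\in U=H^0(Y)$ to $[\eta]|_P$. Since $H^0(S^u\Omega(s))=0$ for $u>l$, we have $H^0(S^{r-1}Y(s))=S^{i-1}U\cdot H^0(S^lY(s))$. So the image of (\ref{eq:prod}) contains the image of $\psi_s$.
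\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By (\ref{eq:lift}) and (\ref{eq:obs}), the Betti numbers of $A_\epsilon$ in degree $n$ are at most those of $T$. So all the vanishing assertions follow from Theorem \ref{thm:T}. If $d\le2n+2$, then $H^0(\sQ\otimes N)=0$, so $O=0$ and the Betti numbers of the two surfaces agree in degree $n$.

Suppose that $d\ge2n+3$. By Lemmas \ref{lem:G} and \ref{lem:descent}, we have $H^1(\wedge^3\sH\otimes N)=0$. So every section of $\wedge^3\sH\otimes N$ lifts to $\sS_k(\wedge^3\bL)$ for all $k$. Its image under $\wedge^3\bL\to\bS\otimes\wedge^2U$ therefore lies in every $I_k$. Now (\ref{eq:lift}) and Lemma \ref{lem:G} give assertion (2).

Suppose in addition that $d\le3n$, so that $0\le s\le n-3$. By (\ref{eq:obs}) and Lemma \ref{lem:obs},
$$
\frac dn\rank\psi_s\le\kappa_{n-2,2}(A_\epsilon,L_\epsilon)\le\frac dn\,h^1(K(j)).
$$
If $2s<n$, the two bounds coincide by Lemma \ref{lem:edge} (2), which proves (1). The lower bound is always positive by Lemma \ref{lem:edge} (3), which proves (3).
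\end{proof}

\begin{example}
For $d=9$ and $d=10$, Theorem \ref{thm:T} and (\ref{eq:euler}) reproduce the tables computed in \cite[Example 4.7]{Park}. The Betti table of a general abelian surface of type $(1,13)$ is
\begin{center}\small
\begin{tabular}{c|cccccccccccc}
 &0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
0&1&-&-&-&-&-&-&-&-&-&-&-\\
1&-&39&169&260&39&-&-&-&-&-&-&-\\
2&-&-&-&156&1170&2262&2457&1690&741&195&26&2\\
3&-&-&-&-&-&-&-&-&-&-&1&-
\end{tabular}
\end{center}
In degree five, the Hilbert function only gives the difference $156-39=117$. The entry $156$ comes from Theorem \ref{thm:A} (1), and the resulting entry $39$ attains the bound in Theorem \ref{thm:A} (2).
\end{example}

\begin{thebibliography}{99}

\bibitem{AEFY} T. Abe, N. Enomoto, M. Feigin, and M. Yoshinaga, \emph{Free reflection multiarrangements and quasi-invariants}, arXiv:2112.06738.

\bibitem{AFPRW} M. Aprodu, G. Farkas, \c S. Papadima, C. Raicu, and J. Weyman, \emph{Koszul modules and Green's conjecture}, Invent. Math. \textbf{218} (2019), 657--720.

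\bibitem{BM} J. Bandlow and G. Musiker, \emph{A new characterization for the $m$-quasiinvariants of $S_n$ and explicit basis for two row hook shapes}, J. Combin. Theory Ser. A \textbf{115} (2008), 1333--1357.

\bibitem{CV} O. Chalykh and A. Veselov, \emph{Commutative rings of partial differential operators and Lie algebras}, Comm. Math. Phys. \textbf{126} (1990), 597--611.

\bibitem{EG} P. Etingof and V. Ginzburg, \emph{On $m$-quasi-invariants of a Coxeter group}, Mosc. Math. J. \textbf{2} (2002), 555--566.

\bibitem{GP} M. Gross and S. Popescu, \emph{Equations of $(1,d)$-polarized abelian surfaces}, Math. Ann. \textbf{310} (1998), 333--377.

\bibitem{Ito} A. Ito, \emph{Higher syzygies on general polarized abelian varieties of type $(1,\dots,1,d)$}, arXiv:2011.09687.

\bibitem{KL} A. K\"uronya and V. Lozovanu, \emph{A Reider-type theorem for higher syzygies on abelian surfaces}, arXiv:1509.08621.

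\bibitem{Park} J. Park, \emph{Syzygies of tangent developable surfaces and K3 carpets via secant varieties}, arXiv:2212.07584.

\bibitem{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem{Rojas} A. Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, arXiv:2107.01896.

\bibitem{Scheja} G. Scheja, \emph{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. \textbf{144} (1961), 345--360.

\bibitem{V1} C. Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a K3 surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\bibitem{V2} C. Voisin, \emph{Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. \textbf{141} (2005), 1163--1190.

\end{thebibliography}

\end{document}
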